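# A polynomial bound for the number of limit cycles outside a set of exponentially small volume

Claude

*Autonomous unpublished manuscript*

## §1. The result

Identify $\mathbb R^2$ with $\mathbb C$, $z=x+iy$, and write a planar polynomial vector field of degree at most $d$ as
$$F=P+iQ=\sum_{j+k\le d}c_{jk}x^jy^k,\qquad c_{jk}\in\mathbb C .$$
Let $\mathcal B_d$ be the polydisc $\{|c_{jk}|\le1\}$, and let $\operatorname{Vol}_V$ be the normalized volume on a set $V$ of fields. Let $N(F)\le\infty$ be the number of closed orbits of $F$; the limit cycles are the isolated ones. Throughout, $d\ge2$, and $C,c$ are positive absolute constants that may change from line to line.

**Theorem 1.** *For every $\lambda\ge1$,*
$$\operatorname{Vol}_{\mathcal B_d}\{N(F)>(d\lambda)^C\}\le e^{-\lambda}.\tag{1.1}$$

Hilbert's sixteenth problem, in Smale's formulation [Sm], asks whether every field of degree $d$ has at most $d^C$ limit cycles. Theorem 1 gives such a bound, in the whole plane, for all but an exponentially small portion of the fields. The estimate also localizes. If $V\subset\mathcal B_d$ is any polydisc of radius $\varepsilon$, then (1.1) with $\lambda+(d+1)(d+2)\log\frac1\varepsilon$ in place of $\lambda$ gives
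$$\operatorname{Vol}_V\{N(F)>(d\lambda\log\tfrac e\varepsilon)^C\}\le e^{-\lambda}.$$
So at most $(d\log\frac e\varepsilon)^C$ limit cycles can survive all $\varepsilon$-perturbations of the coefficients. We obtain no bound for the exceptional fields, and we make no attempt to optimize $C$.

For the mean value we can find the exact order. The *Kostlan field* has coefficients $c_{jk}=\big(\frac{d!}{j!\,k!\,(d-j-k)!}\big)^{1/2}(\xi_{jk}+i\xi'_{jk})$, where the $\xi_{jk},\xi'_{jk}$ are independent standard real Gaussians.

**Theorem 2.** *For the Kostlan field, $\mathbb E\,N(F)\le Cd$.*

Lundberg [L] proved that the mean number of limit cycles in this model is at least $cd$, and conjectured linear growth. By Theorem 2, its order is exactly $d$.

Nazarov, Sodin and Volberg [NSV] estimated volumes of sublevel sets of analytic functions, and proposed a non-linear value-distribution theory in which the members of an analytic family with abnormally many zeroes occupy an exponentially small volume. Limit cycles are a basic test for such a theory, since they are the fixed points of return maps that depend non-linearly on the coefficients. Brudnyi [Br] obtained distributional estimates for small cycles of fields close to a linear centre, where the return map is analytic in a fixed complex domain. In general there is no such domain.

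Finiteness for an individual field is the subject of [I] and [E]; we use no finiteness theorem. Explicit bounds are known for the infinitesimal problem [BNY] and for cycles satisfying various tameness conditions [IP], [IL]; they are iterated exponentials. As far as I know, no polynomial upper bound was available even for the median of $N$.

Several ideas below are borrowed. Rotated vector fields go back to Duff [D], the distortion estimate to Denjoy and Schwartz [Sc], and Jensen's formula was applied to complexified return maps in [IP]. Our boxes are a variant of the analytic charts of Yomdin [Y] and Binyamini and Novikov [BN]. Quantitative hyperbolicity for most parameters is the strategy of Kaloshin and Hunt [KH].

Theorem 1 is assembled from three statements. The exceptional sets in them are projections of Borel sets, hence measurable.

### A. Counting separated hyperbolic orbits

Let $\mu(\gamma)>0$ be the multiplier of a closed orbit $\gamma$.

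**Lemma A.** *Let $L\ge d$, $F\in\mathcal B_d$ and $|\operatorname{Re}c_{0d}|\ge e^{-L}$. Let $\Gamma$ be a family of closed orbits lying in $\{|z|\le e^L,\ |F|\ge e^{-L}\}$, at mutual distances at least $e^{-L}$, with $|\log\mu(\gamma)|\ge e^{-L}$. Then $\#\Gamma\le L^C$.*

### B. Rotating the field

Put $F_\theta=e^{i\theta}F$ for $0\le\theta<2\pi$, and
$$U(F,M)=\{M^{-1}\le|z|\le e^M,\ \ |F(z)|\ge M^{-1}(1+|z|)^d\}.$$
In the next lemma we use the coordinates $z=e^{t+i\varphi}$ and the flat metric $dt^2+d\varphi^2$, and $\alpha=\arg(F/z)$ is the angle of $F$ in these coordinates.

**Lemma B.** *Let $F\in\mathcal B_d$, $M\ge d$ and $\delta=M^{-C}$ with $C$ large. In the $2\delta$-neighbourhood of $U(F,M)$ we have $|F|\ge(1+|z|)^d/2M$ and $|\nabla\alpha|\le1/\delta$. For all $\theta$ outside a set of measure $1/M$, every closed orbit $\gamma\subset U(F,M)$ of $F_\theta$ has the following properties:*

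1. *$|\log\mu(\gamma)|\ge\delta$;*
2. *no other closed orbit of $F_\theta$ meets the $\delta$-neighbourhood of $\gamma$;*
3. *every smooth field making an angle at most $\delta^2$ with $F_\theta$ in that neighbourhood has a closed orbit in the $\delta/3$-neighbourhood of $\gamma$.*

### C. Avoiding the zeroes and infinity

Let $F^\circ$ be the homogeneous part of $F$ of degree $d$. Note that
$$\big||z|^{-d}F(z)-F^\circ(z/|z|)\big|\le Cd^2/|z|\qquad(F\in\mathcal B_d,\ |z|\ge1).\tag{1.2}$$

**Lemma C.** *Let $\lambda\ge1$ and $M=\exp(Cd^2\lambda)$. For all $F\in\mathcal B_d$ outside a set of normalized volume $e^{-\lambda}/2$, we have $|F^\circ|\ge1/M$ on the unit circle, and all closed orbits of $F$ lie in $U(F,M)$.*

### Proof of Theorem 1

Take $M$ from Lemma C and $\delta$ from Lemma B. The rotations $F\mapsto F_\theta$ preserve volume. So, by Fubini's theorem, outside a set of normalized volume $e^{-\lambda}$ the conclusion of Lemma C holds and all closed orbits of $F$ have properties (1)–(3). Fix such an $F$ and $n$ of its closed orbits.

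These orbits may reach $|z|=e^M$, which is too far for Lemma A, so we compress the plane. Put $S=\delta^{-10}$ and
$$\widetilde F=\tfrac z{20}\Big[(1+S^{-4}|z|^2)\operatorname{Re}(\bar zF)+i(1+S^{-2}|z|^2)\operatorname{Im}(\bar zF)\Big]\in\mathcal B_{d+4}.$$
Define $\Psi$ by
$$\Psi'(t)=\frac{1+S^{-2}e^{2t}}{1+S^{-4}e^{2t}},\qquad\lim_{t\to-\infty}(\Psi(t)-t)=0 .$$
The diffeomorphism $(t,\varphi)\mapsto(\Psi(t),\varphi)$ takes $\widetilde F$ to a field whose angle at $(\Psi(t),\varphi)$ is $\alpha(t,\varphi)$.

Suppose that $(\Psi(t),\varphi)$ is within $\delta$ of $U(F,M)$. Since $\Psi'\ge S^2/2$ for $e^t\ge S^2$, the point $z=e^{t+i\varphi}$ satisfies $1/2M\le|z|\le3S^2$. Moreover,
$$|\alpha(t,\varphi)-\alpha(\Psi(t),\varphi)|\le\delta^3,\qquad|F(z)|\ge(1+|z|)^d/4M .$$
For $|z|\le\sqrt S$ this follows from $0\le\Psi(t)-t\le1/S$ and Lemma B; for $|z|\ge\sqrt S$ it follows from (1.2). In particular, $z\in U(\widetilde F,S^{20})$.

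As $1\le\Psi'\le S^2$, rotating $\widetilde F$ by an angle $\theta\in[0,S^{-3}]$ turns its image by at most $1/S$. By (2) and (3), each of these fields $\widetilde F_\theta$ therefore has $n$ distinct closed orbits in $U(\widetilde F,S^{20})\cap\{|z|\le3S^2\}$.

The coefficient of $y^{d+4}$ in $\widetilde F$ has modulus at least $S^{-4}/20M\ge S^{-5}$. Hence we can choose $\theta\in[0,S^{-3}]$ outside the exceptional set of Lemma B for the pair $(\widetilde F,S^{20})$, so that the real part of this coefficient in $\widetilde F_\theta$ has modulus at least $S^{-10}$. Lemma A now applies with $L=C\log S\le Cd^2\lambda$, and gives $n\le(d\lambda)^C$. $\square$

## §2. Proof of Lemma A

Replace $F(z)$ by $(2e^L)^{-d}F(2e^Lz)$ and $L$ by $CL^2$. We may then assume that the orbits lie in $|z|\le\frac12$ and that $L\ge C_0d$, with $C_0$ as large as we wish. From now on $x,y$ are complex variables; a real point is written $p=(x_p,y_p)$. Put
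$$r_0=e^{-L^2},\qquad\rho_0=r_0^{10}.$$

**An auxiliary curve.** Let $f=Q/P$ and $W=PQ_y-QP_y$, so that $f_y=W/P^2$, and let
$$R=(y^2+1)\,P\,(W^2+P^4).$$
This real polynomial has degree $5d+2$, and its coefficient at $y^{5d+2}$ is $(\operatorname{Re}c_{0d})^5$. By *roots* we mean roots of $R(x,\cdot)$. For $|x|,|y|\le10$, the polynomials $P,Q,R$ and their gradients are bounded by $C^d$.

If $|x|,|x'|\le2$ and $|x-x'|\le10r_0$, and $a$ is a root at $x$ with $|a|\le5$, then $|R(x',a)|\le C^dr_0$. Hence
$$a\text{ is within }e^{-3L}\text{ of a root at }x'.\tag{2.1}$$

Given local branches $a(x),b(x)$ of roots and a real constant $\omega$, put $\ell=\frac12(a+b)+\omega$ and consider
$$a-b,\qquad P(x,\ell),\qquad Q(x,\ell),\qquad Q(x,\ell)-\ell'P(x,\ell).\tag{2.2}$$
These are rational functions of degree at most $Cd$ on the curve traced by $(x,a,b)$, which has degree at most $(5d+2)^2$. For fixed $\omega$ they are thus algebraic functions of degree at most $d^C$. Together they have at most $d^C$ branch points, poles and isolated zeroes; the same bound holds for the branch points of the roots.

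Suppose a disc $|x-x_0|<r$ contains none of these points, and let $g\not\equiv0$ be one of the functions (2.2). Then $g$ has no zeroes in the disc and is either constant or at most $d^C$-valent. So the image of $\log g$ contains no disc of radius $\pi(d^C+1)$. By Bloch's theorem there is $D=d^C$ such that
$$|g'|\le D|g|/r,\qquad|g(x)-g(x_0)|\le2Ds\,|g(x_0)|\qquad(|x-x_0|\le sr,\ s\le1/D).\tag{2.3}$$

Put $\sigma=1/(C_1dD)$ with $C_1$ large. Let $\omega$ range over the numbers $j2^{-k}\sigma$ with integers $|j|\le4/\sigma$ and $0\le k\le1+\log_2\frac1{\rho_0}$. Let $\Xi\subset\mathbb C$ consist of all the special points just described, for all these $\omega$. Then $\#\Xi\le L^C$.

**The boxes.** For a real point $p\in[-1,1]^2$ put
$$r=r(p)=\min\{1,\max(r_0,\operatorname{dist}(x_p,\Xi))\},\qquad\rho=\rho(p)=\max\{\rho_0,\ \min_a|y_p-a|\},$$
where $a$ runs over the roots at $x_p$. Since $\pm i$ are roots, $\rho\le\sqrt2$.

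If $\operatorname{dist}(x_p,\Xi)\le r_0$, call $p$ *flat* and put $m_p(x)=y_p$. Otherwise call $p$ *curved*. In that case let $a$ be a branch nearest to $y_p$ at $x_p$, let $a^*(x)=\overline{a(\bar x)}$, which is also a branch, and put
$$m=\tfrac12(a+a^*),\qquad m_p(x)=y_p+m(x)-m(x_p).$$
Applying (2.3) to $a-i$ and $a^*-i$, we get $|m_p'|\le CD/r$ for $|x-x_p|\le r/D$. We can also choose one of our constants $\omega$ so that $\ell=m+\omega$ satisfies $|\ell-m_p|\le\sigma\rho$.

Introduce the coordinates and boxes
$$u=\frac{x-x_p}r,\qquad v=\frac{y-m_p(x)}\rho,\qquad B_p(s)=\{|u|<s,\ |v|<s\}\subset\mathbb C^2 .$$

Let $p$ be curved and let $b$ be any branch. At $x_p$, both $|a-b|$ and $|a^*-b|$ are at most $2|y_p-b|$. So (2.3) gives, on $B_p(s)$ with $s\le1/D$,
$$\big|(y-b(x))-(y_p-b(x_p))\big|\le5Ds\max\{\rho,|y_p-b(x_p)|\}.\tag{2.4}$$

Now consider the real points $p$ with $\operatorname{dist}(x_p,\Xi)\le2r_0$ and $\rho(p)\le e^{-2L}$. By (2.1), each lies within $2e^{-2L}$ of a point $(\xi,a)$ with $\xi\in\Xi$ and $R(\xi,a)=0$. The orbits are $e^{-L}$-separated, so at most $L^C$ of them contain such points. We discard these orbits and denote by $E$ the union of the others.

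**Neighbouring boxes are comparable.** *There is $K_1=CD$ such that, if $p\in E$, $s\le\sigma$ and $q\in B_p(s)$ is real, then*
$$B_p(s)\subset B_q(K_1s),\qquad B_q(s)\subset B_p(K_1s).\tag{2.5}$$

Clearly $r(q)/r(p)\in[\frac12,2]$. Also $\rho(q)/\rho(p)\in[\frac12,2]$: for curved $p$ this follows from (2.4), and for flat $p$ from (2.1), since then $\rho(p)>e^{-2L}$. It remains to check that
$$|m_p'-m_q'|\le CD\rho/r\qquad\text{for }|x-x_p|\le4\sigma r .$$
This is trivial if both points are flat. If both are curved, their nearest branches differ by at most $4\rho$ at $x_q$, and we apply (2.3) to the difference.

If exactly one is flat, then $\operatorname{dist}(x_p,\Xi)\le2r_0$, so $\rho>e^{-2L}$. The branch attached to the curved point is defined in a disc of radius between $r_0$ and $2r_0$. By (2.1) and continuity, it oscillates there by at most $(10d+4)e^{-3L}\le\rho$. Cauchy's inequality finishes the proof of (2.5).

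**Few boxes are needed.** *For $s\le\sigma$, every $E'\subset E$ is covered by at most $L^Cs^{-2}$ boxes $B_p(s)$ with $p\in E'$.*

Choose points $p_j\in E'$ successively, each outside the boxes $B_{p_i}(s)$ already chosen. By (2.5), the real parts of the boxes $B_{p_j}(s/K_1^2)$ are disjoint. Each has mass at least $s^2/K_1^4$ for the measure $dx\,dy/(r\rho)$. The mass of the whole square $[-1,1]^2$ is at most
$$C(\#\Xi+1)\log\tfrac1{r_0}\cdot d\log\tfrac1{\rho_0}\le L^C,$$
which proves the claim.

**The field in a box.** Call $p\in E$ *regular* if, on $B_p(\sigma)$, one of the components $\dot u,\dot v$ of the field has no zeroes and the other is at most $80L$ times it in modulus. *If $p\in E$ is not regular, then only one orbit of $\Gamma$ meets $B_p(\sigma)$.* There are three situations to examine.

*The point $p$ is flat.* Then $\rho>e^{-2L}$. By (2.1), throughout $B_p(\sigma)$ the distance from $y$ to the roots is at least $\rho/2$. Hence $|P|\ge e^{-L}(\rho/2)^d$ and $|dv/du|=r_0|Q|/(\rho|P|)\le1$. So $p$ is regular.

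*The point $p$ is curved and $\rho=\rho_0$.* Then $|P(p)|^5\le|R(p)|\le C^d\rho_0$, and therefore $|Q(p)|\ge e^{-L}/2$. The box is within $2\rho_0$ of the graph of $\ell$. Applying (2.3) to $P(x,\ell)$ and $Q(x,\ell)$, we get $|P|\le C^dr_0^2$ and $|Q|\ge e^{-L}/4$ on the box. Since $|m_p'|\le CD/r_0$,
$$\Big|\frac{du}{dv}\Big|=\frac{\rho_0}r\,\frac{|P|}{|Q-m_p'P|}\le1,$$
and $p$ is regular.

*The point $p$ is curved and $\rho>\rho_0$.* The function $f_y+i=(W+iP^2)/P^2$ is $i$ times a product of $4d$ factors $(y-b(x))^{\pm1}$. Put $\Lambda=r|f_y(p)+i|$. By (2.4) and the choice of $\sigma$, on $B_p(100\sigma)$ we have
$$P\ne0,\qquad r|f_y-f_y(p)|\le0.1\Lambda,\qquad r|f_y|\le1.1\Lambda .$$
Write
$$\frac{dv}{du}=g(x)+\frac r\rho\int_{\ell(x)}^yf_y\,dy,\qquad g=\frac r\rho\big(f(x,\ell)-\ell'\big),\qquad g_0=g(x_p).$$
Up to a constant factor, $g$ is a ratio of two functions (2.2), so $|g-g_0|\le0.1|g_0|$ on $B_p(100\sigma)$. On $B_p(\sigma)$ this yields
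$$|dv/du-g_0|\le0.1|g_0|+2.2\,\sigma\Lambda .$$
If $|g_0|\ge5\sigma\Lambda$, then either $|dv/du|\le2$ or $|du/dv|\le3$ throughout $B_p(\sigma)$. If $|g_0|<5\sigma\Lambda\le50L$, then $|dv/du|\le80L$. In both cases $p$ is regular.

Suppose finally that $|g_0|<5\sigma\Lambda$ and $\sigma\Lambda>10L$. On the real part of $B_p(100\sigma)$, the function $rf_y$ has constant sign and modulus at least $0.8\Lambda$. Reversing $u$ if necessary, assume it is negative. On the sides $v=\pm20\sigma$,
$$\pm\,dv/du\le5.5\,\sigma\Lambda-0.8\cdot19\,\sigma\Lambda<0 .$$
Thus any two trajectories meeting the real part of $B_p(\sigma)$ stay in $|v|<20\sigma$ until $u=2\sigma$. On the interval $\sigma\le u\le2\sigma$ their difference is multiplied by at most $e^{-0.8\sigma\Lambda}\le e^{-8L}$. Two orbits of $\Gamma$ cannot come this close, and the assertion is proved.

Cover the non-regular points by $L^C$ boxes $B_p(\sigma)$ centred at such points, and discard the corresponding orbits. From now on, all points of $E$ are regular.

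**The return map.** Fix $K=L^C$ larger than $1/\sigma$, $K_1$, $160L$ and the factor $L^C$ in the covering estimate.

Suppose, say, that $|dv/du|\le80L$ on $B_p(\sigma)$; otherwise interchange $u$ and $v$. Let $\tau_p(\zeta)$ be the point $u=0$, $v=\zeta$. For $s\le K^{-2}$, the solution through any point of $B_p(s)$ reaches this transversal inside $B_p(Ks)$, at a point $\tau_p(H_p)$. The function $H_p$ is a holomorphic first integral in $B_p(K^{-2})$, real at real points. Recall that a closed orbit in the plane meets a transversal arc at most once.

Let $\gamma$ be one of the remaining orbits. Reversing time if necessary, assume $\mu=\mu(\gamma)<1$. Cover $\gamma$ by at most $K^{13}$ boxes $B_p(K^{-6})$ with $p\in\gamma$. Since $\gamma$ meets the real transversal only at $p$, the set $\gamma\cap B_p(K^{-6})$ lies on a single open arc of $\gamma$ contained in $B_p(K^{-5})$. By (2.5), we can therefore divide $\gamma$ by points $p_0,p_1,\dots,p_n=p_0$, $n\le K^{13}$, so that the arc from $p_j$ to $p_{j+1}$ lies in $B_{p_j}(K^{-3})\cap B_{p_{j+1}}(K^{-3})$.

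By (2.5) again, the correspondence map $h_j=H_{p_{j+1}}\circ\tau_{p_j}$ is holomorphic and bounded by $1$ for $|\zeta|<K^{-3}$, and $h_j(0)=0$. The same holds for $H_{p_j}\circ\tau_{p_{j+1}}$, which is its inverse near $0$. Cauchy's inequalities give $|h_j'(0)|\ge K^{-3}$ and
$$|h_j(\zeta)|\le|h_j'(0)|\,|\zeta|\,(1+2K^9|\zeta|)\qquad(|\zeta|\le K^{-3}/2).$$

The product of all the $h_j'(0)$ is $\mu<1$. Relabel the points cyclically, starting at an index where the partial product of the $|h_j'(0)|$ is largest. Then all partial products are at most $1$. Put $\eta=K^{-22}/8$. By induction, for $|\zeta|\le\eta$ all the compositions $h_j\circ\dots\circ h_0$ are defined and bounded by $|\zeta|(1+4K^9\eta)^n\le2|\zeta|$.

Let $\Pi$ be the full composition. The function $\Pi(\zeta)/\zeta-1$ is holomorphic and bounded by $3$ for $|\zeta|\le\eta$. Its modulus at the origin is $1-\mu\ge e^{-L}/2$. By Jensen's formula, $\Pi$ has at most $2L$ fixed points in $|\zeta|\le\eta/2$.

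A closed orbit meeting $B_{p_0}(\eta/2K)$ passes through some $\tau_{p_0}(\zeta)$ with real $|\zeta|<\eta/2$. It then passes through $\tau_{p_0}(\Pi(\zeta))$ as well, so $\Pi(\zeta)=\zeta$.

Thus each remaining orbit contains a point $p_0$ whose box $B_{p_0}(\eta/2K)$ meets at most $2L$ closed orbits. The set of these points is covered by $L^C$ of their boxes, and Lemma A follows. $\square$

## §3. Proof of Lemma B

**The angle function.** If $\theta-\theta'\notin\pi\mathbb Z$, then $F_{\theta'}$ crosses a closed orbit of $F_\theta$ everywhere in the same direction. By Jordan's theorem,
$$\text{closed orbits of }F_\theta\text{ and }F_{\theta'}\text{ are disjoint.}\tag{3.1}$$
So on the union $\Omega$ of the closed orbits of all the $F_\theta$ there is a function $\Theta:\Omega\to\mathbb R/\pi\mathbb Z$ whose level set $\{\Theta=\theta\}$ consists of the closed orbits of $F_\theta$.

Work in either of the flat coordinates $z$ or $\log z$, and let $\alpha$ be the angle of $F$ in that coordinate. Let $\gamma$ be a closed orbit of $F_\theta$, with arc length $s$, curvature $\kappa=\partial_s\alpha$, and signed normal coordinate $w$. If the field is turned by a small angle $\epsilon$, which may depend on the point, its trajectories satisfy
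$$w'=(1-\kappa w)\tan\big(\alpha(s,w)-\alpha(s,0)+\epsilon\big)=a(s)w+\epsilon+O(A^2w^2+\epsilon^2).\tag{3.2}$$
Here $a=\partial_w\alpha(s,0)$, the number $A\ge1$ bounds the first two derivatives of $\alpha$, and $|w|\le c/A$.

For constant $\epsilon$, the period map of (3.2) has a positive derivative in $\epsilon$. By the implicit function theorem, each small $w(0)$ gives a periodic solution for exactly one small $\epsilon$. Hence $\Omega$ is open and $\Theta$ is smooth.

Put $k(s)=\partial_w\Theta(s,0)$, so that $|k|=|\nabla\Theta|$ on $\gamma$. Differentiating this family of periodic solutions gives $\dot w'=a\dot w+\dot\epsilon$ and $k\dot w=\dot\epsilon$. Consequently,
$$k'=-ak-k^2.\tag{3.3}$$
So $k$ either vanishes identically or has no zeroes. At a maximum of $|k|>0$ we have $k=-a$, whence $|k|\le A$. If $k\ne0$, then
$$h=1/k\quad\text{satisfies}\quad h'=ah+1,\qquad\text{and}\qquad\log\mu=\oint a\,ds=-\oint k\,ds .\tag{3.4}$$

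**For most angles, $k$ is nowhere small.** Now use the coordinate $\log z$. The first two derivatives of $F$ are bounded by $Cd^4(1+|z|)^d$. So there is a large $A=M^C$ such that, in the $1/A$-neighbourhood of $U=U(F,M)$, we have $|F|\ge(1+|z|)^d/2M$ and the first two derivatives of $\alpha$ are bounded by $A$. Put $\delta=A^{-20}$.

Along a closed orbit in $U$, the argument of $F$ changes by $2\pi$, so the orbit has length at least $1/A$. By (3.3), $|k'|\le2A|k|$. Therefore, if $|k|\le A^{-3}$ at one of its points, then $|k|\le9A^{-3}$ on an arc of length $1/A$. By the coarea formula,
$$\int_0^\pi\operatorname{Length}\big(U\cap\{\Theta=\theta,\ |\nabla\Theta|\le9A^{-3}\}\big)\,d\theta\le9A^{-3}\operatorname{Area}(U)\le CMA^{-3}.$$
So, for $\theta$ outside a set of measure $CMA^{-2}\le1/M$, we have $A^{-3}\le|k|\le A$ on every closed orbit in $U$.

**Properties (1)–(3).** The first follows from (3.4). For the others, reverse time if necessary so that $k>0$. Then $A^{-1}\le h\le A^3$.

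Let $0<b\le\sqrt\delta$. By (3.2) and (3.4), on the curves $w=\pm bh(s)$,
$$\pm(w\mp bh)'\le-b/2+2|\epsilon| .$$
For $\epsilon=0$ this shows that $|w|/h$ decays exponentially along every trajectory starting in $|w|\le\sqrt\delta\,h$. That region contains the $\delta$-neighbourhood of $\gamma$, which proves (2).

For $|\epsilon|\le\delta^2$ take $b=\delta^{3/2}$. The period map sends the interval $|w|\le bh(0)$ into itself, and so has a fixed point. The corresponding closed orbit satisfies $|w|\le bh<\delta/3$, which proves (3). $\square$

## §4. Proof of Lemma C

**Closed orbits do not go deep into a half-cylinder.** Represent a punctured neighbourhood of infinity, or of a point $z_0$, as a half-cylinder $t\ge0$, with $z=\varrho e^{t+i\varphi}$ or $z=z_0+\varrho e^{-t-i\varphi}$. Let $0<\varepsilon\le c$ and $\eta=\varepsilon^4$. Suppose that the angle of $F$ in these coordinates satisfies
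$$|\alpha(t,\varphi)-\beta(\varphi)|\le\eta,$$
where $\beta$ is a smooth self-map of the circle that has at most $n$ critical values and takes every other value at most $n$ times. Put
$$T(\theta)=2\int_0^{2\pi}\frac{d\varphi}{\max\{|\sin(\beta+\theta)|,\eta\}} .$$

*For $\theta$ outside a set of measure $Cn^3\varepsilon$, no closed orbit of $F_\theta$ lies entirely in the half-cylinder, and none reaches the height $t=T(\theta)$.*

The trajectories satisfy $\dot t=\cos(\alpha+\theta)$ and $\dot\varphi=\sin(\alpha+\theta)$. First remove the $\theta$ for which $\beta+\theta$ has a critical value within $\varepsilon$ of $\pi\mathbb Z$.

Suppose that $\beta+\theta$ omits $\pi\mathbb Z$; these $\theta$ lie in at most two intervals. The extreme values of $\beta+\theta$ are critical, so it stays at distance at least $\varepsilon$ from $\pi\mathbb Z$. During one turn around the cylinder, $t$ varies by less than $T(\theta)$, and its net change is
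$$\int_0^{2\pi}\cot(\beta+\theta)\,d\varphi+O(\varepsilon^2).$$
The derivative of this integral in $\theta$ is at most $-2\pi$. After removing a set of measure $C\varepsilon$, its modulus exceeds $\varepsilon$. A trajectory that stays in the half-cylinder, or reaches the height $T(\theta)$, then escapes to $t=+\infty$ in one direction of time.

Now suppose that $\beta+\theta$ meets $\pi\mathbb Z$. The set where it is within $2\eta$ of $\pi\mathbb Z$ consists of vertical *strips*. In each strip $\beta$ is strictly monotone and $\dot t$ has constant sign. The field either enters a strip through both edges or leaves it through both; call the strip *absorbing* or *repelling* accordingly. In the gaps between the strips $\dot\varphi\ne0$, and the variation of $t$ across a gap is less than $T(\theta)$.

While a trajectory stays in the half-cylinder, it visits at most a repelling strip, a gap and an absorbing strip, in this order. So it cannot close up there. A closed orbit reaching the height $T(\theta)$ must contain an *excursion*: an arc in the half-cylinder that starts on $t=0$ going up in a repelling strip, and returns to $t=0$ going down in an absorbing strip. At its start $\beta+\theta$ is within $2\eta$ of $0$, and at its end it is within $2\eta$ of $\pi$, modulo $2\pi$. In both strips $\beta'>0$.

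Split the remaining $\theta$ into $Cn$ intervals $J$ of length at most $1$, and let $J'$ be the $2\eta$-neighbourhood of $J$. Each of the disjoint sets $\beta^{-1}(-J')$ and $\beta^{-1}(\pi-J')$ consists of at most $n$ arcs on which $\beta$ is monotone.

Consider two excursions, for $\theta_1,\theta_2\in J$ with $\theta_2>\theta_1+4\eta$, that start in the same arc and end in the same arc. Since $\beta$ increases on both arcs, on each of them the endpoint for $\theta_2$ precedes the endpoint for $\theta_1$. The four endpoints thus alternate on the circle $t=0$, so the excursions intersect. This contradicts (3.1). Hence the $\theta\in J$ that admit an excursion have measure at most $4\eta n^2$, and the assertion is proved.

**Generic fields.** Put
$$\varepsilon=e^{-C_0d\lambda},\qquad\varrho=\varepsilon^{-6},\qquad\Lambda=\varepsilon^{-7d},\qquad\varkappa=\Lambda^{-10},$$
with $C_0$ large. Then $\Lambda$ bounds $F$ and its first two differentials in $|z|\le\varrho+1$. Outside a set of normalized volume $C^d\varepsilon$, the following rotation-invariant conditions hold:

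(a) $|F(0)|\ge\varepsilon$, and $|F^\circ|\ge\varepsilon$ on the unit circle;

(b) if $|z|\le\varrho$ and $|F(z)|\le\varkappa^2$, then $\|DF(z)^{-1}\|\le1/\varkappa$.

Indeed, $|F(0)|<\varepsilon$ has probability $\varepsilon^2$. If the second part of (a) fails, then $|F^\circ|\le2\varepsilon$ on an arc of length $c\varepsilon/d^3$, while at each fixed point of the circle this has probability at most $C^d\varepsilon^2$. If (b) fails, then $|F|\le C\Lambda\varkappa^2$ on a rectangle with sides $\varkappa$ and $\varkappa^2$. Integrating first in $c_{00}$, we see that the mean area of this sublevel set in $|z|\le\varrho+1$ is at most $C\varrho^2\Lambda^2\varkappa^4\le\varepsilon\varkappa^3$. In both cases Markov's inequality applies.

Fix $F$ satisfying (a) and (b). By (1.2), $|F|\ge\varepsilon|z|^d/2$ for $|z|\ge\varrho$. So all zeroes of $F$ lie in $|z|<\varrho$ and are non-degenerate. By Bézout's theorem there are at most $d^2$ of them.

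**Infinity.** In $|z|\ge\varrho$, the half-cylinder statement applies with $\beta=\arg F^\circ(e^{i\varphi})-\varphi$ and $n=4d$, by (1.2). Outside its exceptional set of $\theta$, the closed orbits satisfy $\log|z|\le\log\varrho+4\pi\varepsilon^{-4}$.

**The origin and the saddles.** In the disc of radius $\varkappa^2$ about the origin, the statement applies with $\beta=\varphi+\text{const}$. In the disc of the same radius about a saddle $z_0$, it applies with
$$\beta=\pi+\varphi+\arg\big(DF(z_0)e^{-i\varphi}\big).$$
In both cases $\beta'\ge1$ and $\beta$ has degree at most $2$, so $T(\theta)\le C\log\frac1\varepsilon$. Outside the exceptional sets of $\theta$, the closed orbits stay at distance at least $\varkappa^C$ from these points.

**The other zeroes.** Let $G=DF_\theta(z_0)$ have positive determinant; then $\det G\ge\varkappa^2$. As a function of $\theta$, the trace of $G$ is a sinusoid of amplitude at least $2\sqrt{\det G}$. So $|\operatorname{tr}G|\ge\varepsilon\varkappa$ outside a set of measure $C\varepsilon$.

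Put $w=z-z_0$ and $V=|Gw|^2+\det G\,|w|^2$. By the Cayley–Hamilton identity, the derivative of $V$ along $F_\theta$ is
$$\dot V=2\operatorname{tr}G\,|Gw|^2+O(\Lambda^3|w|^3).$$
It has constant sign for $0<|w|\le\varkappa^4$. Also $\varkappa^2|w|^2\le V\le2\Lambda^2|w|^2$. A trajectory entering $|w|\le\varkappa^6$ therefore stays in $|w|<\varkappa^4$ in one direction of time, with $V$ strictly decreasing. It is not closed.

**Conclusion.** We have removed a set of $\theta$ of measure at most $Cd^3\varepsilon$. For the other $\theta$, the closed orbits keep distance at least $\varkappa^{C_2}$ from the origin and from all zeroes, where $C_2\ge6$ is absolute. By (b) and the Newton–Kantorovich theorem, a point with $|z|\le\varrho$ and $|F(z)|\le\varkappa^{C_2+2}$ is within $2\varkappa^{C_2+1}$ of a zero. So the closed orbits lie in $U(F,M)$ with $M=\varkappa^{-C}=\exp(Cd^2\lambda)$. Fubini's theorem in $(F,\theta)$ completes the proof. $\square$

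## §5. Proof of Theorem 2

**An averaged Bendixson–Dulac inequality.** Use the notation of §3 in the Euclidean coordinate, so that $\alpha=\arg F$, and put $\tau=F_\theta/|F|$. By the coarea formula, for almost every $\theta$ we have $k\ne0$ on all closed orbits of $F_\theta$. Since $a=\operatorname{div}\tau$, (3.4) gives $(\psi h)'=\psi+h\operatorname{div}(\psi\tau)$ for any smooth $\psi$. Hence
$$\oint_\gamma\psi\,ds\le\oint_\gamma\frac{|\operatorname{div}(\psi\tau)|}{|\nabla\Theta|}\,ds.\tag{5.1}$$

Suppose that a function $I(z)\ge0$ has the following property: for every orbit $\gamma$ of some class there is $\psi\ge0$, depending on $\gamma$, with $\oint_\gamma\psi\,ds>0$ and
$$|\operatorname{div}(\psi\tau)|\le I\oint_\gamma\psi\,ds\quad\text{on }\gamma .$$
Let $N'(\theta)$ count the orbits of $F_\theta$ in this class. Then (5.1) and the coarea formula give
$$\int_0^\pi N'(\theta)\,d\theta\le\int_{\mathbb R^2}I\,dx\,dy.\tag{5.2}$$
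The Kostlan law is invariant under $F\mapsto F_\theta$. So it suffices to construct $I$ with $\mathbb E\int I\le Cd$, apart from a negligible class of orbits.

**The local scale.** Put $\langle z\rangle=\sqrt{1+|z|^2}$ and $G=F/\langle z\rangle^d$. In terms of the point $(x,y,1)/\langle z\rangle$ of the unit sphere, the two components of $G$ are independent Gaussian fields with covariance $\cos^d(\text{distance})$. Put
$$G_z(\zeta)=G\big(z+\langle z\rangle\zeta/\sqrt d\big),\qquad A(z)=2+\|G_z\|_{C^2(|\zeta|\le1/2)},\qquad J(z)=|\det DG_z(0)| .$$

Differentiation of the covariance gives the following facts. The value $G(z)$ is a standard Gaussian vector, independent of $DG_z(0)$. The angular and radial derivatives of $G_z$ at $0$ are independent Gaussian vectors of sizes $1$ and $1/\langle z\rangle$, so $\mathbb EJ\le C/\langle z\rangle$. The derivatives of $G_z$ of order at most $4$ have bounded variances in $|\zeta|\le\frac12$; by Sobolev's inequality, $\mathbb E[A^2\mid G(z)=0]\le C$. Finally,
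$$\xi(z):=\langle z\rangle|\nabla\alpha|/\sqrt d\le|DG_z(0)|/|G(z)|\qquad\text{satisfies}\qquad\mathbb E\,\xi^{5/3}\le C .$$

Almost surely all zeroes $z_0$ of $F$ are non-degenerate. By the weighted Kac–Rice formula [AW, Chapter 6], their mean number is at most $Cd$, and
$$\mathbb E\sum_{z_0}\langle z_0\rangle^{1/4}A(z_0)J(z_0)^{-1/2}\le Cd\int\langle z\rangle^{-7/4}\,\mathbb E\big[AJ^{1/2}\mid G(z)=0\big]\,dx\,dy\le Cd.\tag{5.3}$$

**Very distant orbits.** The coefficient vector has density at most $1$, and $\max|c_{jk}|\le e^{Cd\lambda}$ with probability at least $1-e^{-\lambda}$. Since $N$ is unchanged when $F$ is multiplied by a positive constant, (1.1) with $Cd^3\lambda$ in place of $\lambda$ gives $\mathbb P\{N>(d\lambda)^C\}\le2e^{-\lambda}$. Thus $\mathbb EN^2\le d^C$, and we may assume that $d$ is large.

Put $\varepsilon=e^{-\sqrt d}$ and $\varrho=\varepsilon^{-8}$. With probability at least $1-d^C\varepsilon$, the $C^1$-norm of $G$ on the sphere is at most $1/\varepsilon$ and $|G|\ge\varepsilon^2$ on the equator. (Given the first event, failure of the second forces $|G|\le2\varepsilon^2$ on an arc of length $\varepsilon^3$.) The half-cylinder statement of §4 then applies in $|z|\ge\varrho$.

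So the probability that some closed orbit lies entirely in $|z|\ge\varrho$ is at most $d^C\varepsilon$. By the Cauchy–Schwarz inequality, such orbits contribute at most $C$ to $\mathbb EN$.

Every other closed orbit $\gamma$ meets $|z|\le\varrho$ and surrounds a zero $z_0$. Use the variable $\zeta$ attached to $z_0$; the form $I\,dx\,dy$ in (5.2) does not depend on the unit of length. Put
$$A=A(z_0),\qquad s_0=J(z_0)/2A^2\le\tfrac12,\qquad s=\max_\gamma|\zeta| .$$
We take for $I$ the sum, over all zeroes and over the three cases below, of the functions obtained.

**Small orbits: $s\le s_0$.** Take $\psi\tau=e^{i\theta}G_{z_0}$. For $|\zeta|\le s_0$ we have $|G_{z_0}|\ge As_0|\zeta|$, so $\oint\psi\ge As_0s^2/4$. The divergence of $\psi\tau$ has zero integral over the interior of $\gamma$, and hence vanishes somewhere there. So it is at most $CAs$ on $\gamma$.

We may therefore take $C/(s_0|\zeta|)$ on the disc $|\zeta|\le s_0$. The integral of this function is at most $C$, and the sum over the zeroes has mean at most $Cd$.

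**Intermediate orbits: $s_0<s\le\sqrt d/2$.** On such an orbit $\langle z\rangle$ is comparable to $\langle z_0\rangle$. Take $\psi=1$. By Young's inequality, in the variable $\zeta$,
$$\frac{|\operatorname{div}\tau|}{\operatorname{Length}\gamma}\le\frac{C\xi}s\le C\langle z\rangle^{-1/6}\xi^{5/3}+C\langle z_0\rangle^{1/4}\max\{|\zeta|,s_0\}^{-5/2}.$$
In the variable $z$, the first term is at most $Cd\langle z\rangle^{-13/6}\xi^{5/3}$. It does not depend on $z_0$, so we include it only once, and its mean integral is at most $Cd$. The integral of the second term is at most $C\langle z_0\rangle^{1/4}s_0^{-1/2}$. By (5.3), its sum over the zeroes has mean at most $Cd$.

**Large orbits: $s>\sqrt d/2$.** Take $\psi=\chi/\langle z\rangle$, where $\chi$ is a smooth cut-off equal to $1$ for $|z|\le2\varrho$ and to $0$ for $|z|\ge4\varrho$, with $|\nabla\chi|\le1/\varrho$. Choose $z_1\in\gamma$ with $|z_1|\le\varrho$. The orbit leaves the disc of radius $\langle z_1\rangle/10$ about $z_1$, since otherwise $s\le\sqrt d/2$. Hence $\oint\psi\,ds\ge c$.

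We may take $C(\sqrt d\,\xi+1)\langle z\rangle^{-2}$ on $|z|\le4\varrho$. Its mean integral is at most $C\sqrt d\,\log\varrho\le Cd$. This proves Theorem 2. $\square$

## §6. An example

Inequality (5.1) also gives a sharp bound that holds for every field. Let $\mathcal L(\theta)$ be the total length of the closed orbits of $F_\theta$ contained in a disc $\Delta$ of radius $\varrho$. Take $\psi=1$ and apply the coarea formula to $\Theta$ and then to $\alpha$:
$$\int_0^\pi\mathcal L(\theta)\,d\theta\le\int_\Delta|\nabla\alpha|\,dx\,dy=\int_0^\pi\operatorname{Length}\big(\Delta\cap\{\alpha\equiv\vartheta\bmod\pi\}\big)\,d\vartheta .$$
The isoclines are algebraic curves of degree at most $d$. By Crofton's formula, their length in $\Delta$ is at most $\pi d\varrho$. Therefore
$$\frac1\pi\int_0^\pi\mathcal L(\theta)\,d\theta\le\pi d\varrho .$$

The constant $\pi$ cannot be lowered. Let $d$ be odd, and let $p$ be a real polynomial of degree $(d-1)/2$ whose zeroes are simple, real and slightly smaller than $\varrho^2$. For $F=z\,(i+Tp(|z|^2))$, every circle on which $p(|z|^2)=T^{-1}\tan\theta$ is a closed orbit of $F_\theta$. When $T$ is large, for most $\theta$ there are $(d-1)/2$ such circles in $|z|<\varrho$. Their total length is as close as we wish to $\pi(d-1)\varrho$.
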